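# Rational curves on almost homogeneous varieties and homology stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety on which a connected linear algebraic group $G$ acts with a dense orbit $G/\Gamma$, where $\Gamma$ is finite. When $G$ is solvable and $\Gamma$ is trivial, Boyer, Hurtubise and Milgram showed that the spaces of based rational curves on $X$ approximate $\Omega^2X$ in a range of degrees.

We prove this approximation (in integral homology, with a linear range) for arbitrary $G$ and $\Gamma$, provided that the boundary has normal crossings and that one discards the curves lifting to an intermediate covering of $G/\Gamma$. For solvable $G$ neither proviso is needed. In particular, the homological Cohen–Jones–Segal conjecture holds for all smooth projective spherical varieties.

## 1. Introduction

For a smooth complex projective variety $X$ with basepoint $x_0$ and a class $\beta\in H_2(X;\mathbb Z)$, let $\mathrm{Rat}_\beta(X)$ be the space of holomorphic maps $f\colon\mathbb P^1\to X$ of class $\beta$ with $f(\infty)=x_0$. Segal [Seg79] proved that, for projective spaces, the inclusion
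$$\mathrm{Rat}_\beta(X)\longrightarrow\Omega^2_\beta X \tag{1.1}$$
is an equivalence in a range that grows with $\beta$. This was extended to flag manifolds [BHMM94], to toric varieties [Gue95] and then to all varieties with a *free* dense orbit of a *solvable* group [BHM01]. The last paper asks for the most general target with this property, and Cohen, Jones and Segal [CJS00] proposed that it should hold much more widely.

The version of their conjecture that is relevant to Manin's conjecture asks that (1.1) be a homology isomorphism in a range that is linear in the distance from $\beta$ to the boundary of the cone of nef curves. Outside the group-theoretic examples, results of this kind have been proved for quintic and quartic del Pezzo surfaces [DT24, DLTT25]; see [Tan26] for a survey. We measure the position of $\beta$ by
$$\delta(\beta)=\inf\{\beta\cdot Y \mid Y\subset X\text{ a prime divisor}\}.$$
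On the cone of nef curves, this is at least a constant multiple of the distance to the boundary.

**Full curves.** Suppose that a connected linear algebraic group $G$ acts on $X$, and that $x_0$ has dense orbit $U$ and finite stabiliser $\Gamma$. Write $D=X\smallsetminus U$. We call $f$ *full* if the pullback of the covering $G\to U$ to $f^{-1}(U)$ is connected. The full curves form an open subspace $\mathrm{Rat}^{\mathrm f}_\beta(X)\subseteq\mathrm{Rat}_\beta(X)$. The other curves lift to $G/\Gamma'$ for a proper subgroup $\Gamma'<\Gamma$, and play the role of the thin set in Manin's conjecture.

**Homological stability.** Our main result is the following.

**Theorem A** (Theorem 6.1). *Suppose that $G$ is solvable or that $D$ has normal crossings. There is a constant $C$ such that*
$$H_i(\mathrm{Rat}^{\mathrm f}_\beta(X);\mathbb Z)\longrightarrow H_i(\Omega^2_\beta X;\mathbb Z)$$
*is an isomorphism whenever $\delta(\beta)\geq C(i+1)$. If $\Gamma$ is nilpotent, in particular if $G$ is solvable, the same holds for $\mathrm{Rat}_\beta(X)$.*

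**Corollary B.** *Let $X$ be a smooth projective spherical variety, based in the open orbit of a Borel subgroup, and let $D_1,\ldots,D_r$ be the Borel-stable prime divisors. There is a constant $C$ such that (1.1) is an isomorphism on $H_i(-;\mathbb Z)$ whenever $\min_j\beta\cdot D_j\geq C(i+1)$.*

**Example 1.1** (*Relation with the result of* [BHM01]). Proposition 2.7 of [BHM01] covers the spherical varieties for which a certain diagonalisable stabiliser is connected. This already fails for the variety of complete quadrics in $\mathbb P^{n-1}$, $n\geq 3$, where the stabiliser is $(\mathbb Z/2)^{n-1}$. Corollary B removes the restriction. On the other hand, [BHM01] also treats homotopy groups, which we do not.

**Example 1.2** (*Non-solvable groups*). By equivariant resolution, every $G/\Gamma$ has compactifications to which Theorem A applies. Only the left action is required to extend, so the theorem goes beyond [BHM01] even when $\Gamma$ is trivial. Taking $G=\mathrm{GL}_n$ and $\Gamma$ one of Saltman's groups [Sal84] gives examples that are not stably rational.

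Manin's conjecture over number fields has recently been proved for related classes of compactifications [Man26]. The preprint [Sta26] also addresses stability, for rationally connected varieties; we have not been able to consult its statements, and nothing below depends on it.

**Principal parts and bundles.** Following Gravesen [Gra89] and [BHM01], we describe a curve by its principal parts at the points where it meets $D$. Two new difficulties arise. First, the principal parts are linked by monodromy in $\Gamma$. We deal with this using the stability theorem of Landesman and Levy [LL25] for Hurwitz spaces.

Second, a collection of principal parts defines a $G$-bundle on $\mathbb P^1$, and it comes from a curve only if this bundle is trivial. For non-solvable $G$ this removes a divisor, which changes the homology in low degrees. We move this divisor in a family parametrised by a Schubert variety, and show that the homology of its complement stays constant in a range.

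**Outline.** Section 2 constructs the manifold of principal parts. Section 3 proves that it is homologically stable, and section 4 identifies its stable homology. Section 5 compares it with the space of rational curves, assuming a positivity condition. Section 6 verifies this condition and proves the theorems.

## 2. Spaces of principal parts

**Notation 2.1.** Fix $X,G,x_0,\Gamma,U,D$ as above, and a closed embedding of $G$ in a special linear group. The letter $C$ denotes constants depending only on these data, and may change from line to line. Coefficients lie in an arbitrary field $\mathbb K$ unless stated otherwise.

Since $U$ is affine, $D$ is a union of prime divisors $D_1,\ldots,D_r$. Since $\mathrm{Pic}(U)$ is torsion, the very ample divisors supported on $D$ span $\mathbb Q^r$. The variety $X$ is unirational, hence simply connected, so the conjugates of the monodromies around the $D_j$ generate $\Gamma$. The infinitesimal action $\alpha\colon\mathfrak g\otimes\mathcal O_X\to T_X$ is invertible over $U$, and we write $\sum\kappa_jD_j$ for the divisor of $\det\alpha$.

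A holomorphic germ $h\colon(\mathbb C,0)\to X$ not contained in $D$ has a *contact* $m=(\operatorname{ord}_0h^*D_j)_j\in\mathbb N^r$. We put $|m|=\sum m_j$. A lift $\tilde h$ of $h$ to $G$ is a function of $z^{1/|\Gamma|}$. As $\mathbb C[G]$ is integral over $\mathbb C[U]$,
$$\text{the entries of }\tilde h^{\pm1}\text{ are meromorphic, with poles of order at most }C|m|. \tag{2.1}$$

**Definition 2.2** (*Positive maps*). Let $Y\subseteq\mathbb P^1$ be a surface. The *poles* of a continuous map $f\colon Y\to X$ are the points of $f^{-1}(D)$. We call $f$ *positive* if it has no poles on $\partial Y$ and can be written locally as $f=g\cdot h$, where $g$ is a continuous map to $G$ and $h$ is holomorphic and not contained in $D$. A pole is *simple* if its contact has $|m|=1$.

A *family* of positive maps over a compact polyhedron $K$ is a continuous map $K\times Y\to X$, without poles on $K\times\partial Y$, that has such local factorisations with $g$ and $h$ jointly continuous. Spaces of positive maps are understood through these families, that is, as simplicial sets. A related model appears in [DT24].

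Away from the poles a factorisation always exists, with $h$ constant. If $gh=g'h'$, then $g^{-1}g'$ is holomorphic away from the poles because $\Gamma$ is finite, and hence everywhere. The local factorisations of $f$ therefore form a holomorphic principal $G$-bundle.

**Lemma 2.3.** *Let $Y\subset\mathbb C$ be compact and convex, and let $o\in Y$. A family of positive maps defined near $Y$ has a factorisation near $Y$ with $g(o)=1$. Any such factorisation over a subpolyhedron extends.*

*Proof.* For one parameter value, the bundle of factorisations is trivial near $Y$ by Grauert's theorem. Cartan's splitting lemma extends a trivialisation to nearby parameter values. The normalised factorisations form a torsor under the group of holomorphic germs $(Y,o)\to(G,1)$. This group is contracted by dilation, so the local choices can be patched. ∎

In particular, families may be glued along subpolyhedra.

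**Definition 2.4.** Let $M$ be the set of positive maps $\mathbb C\to X$ that have finitely many poles and equal $x_0$ for $\operatorname{Im}z\ll0$, modulo continuous maps $\mathbb C\to G$ that equal $1$ for $\operatorname{Im}z\ll0$. Write $M_n$ for the subset with total contact $n\in\mathbb N^r$, and $M(V)$ for the subset whose poles lie in $V$.

Equivalently, a point of $M$ consists of:

- a finite set of poles;
- a principal $\Gamma$-covering of its complement, trivialised for $\operatorname{Im}z\ll0$;
- a *principal part* at each pole, namely a holomorphic germ $h$ together with an identification of $h^*G$ with this covering, modulo holomorphic germs of maps to $G$.

**Lemma 2.5.** *The set $M_n$ is a complex manifold of dimension $\kappa\cdot n$. Near a point whose poles lie in disjoint discs $\Delta_i$, the manifold $M$ is isomorphic to an open subset of $\prod_iM(\Delta_i)$. For $V$ non-empty, open and convex, $M(V)\to M$ is a weak equivalence.*

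*Proof.* Let $\Delta$ be a disc with lowest point $o$. Let $\mathcal H$ be the space of continuous maps $h\colon\overline\Delta\to X$ that are holomorphic on $\Delta$ and satisfy $h(\partial\Delta)\subset U$ and $h(o)=x_0$. This is a complex Banach manifold [For07]. Let $\mathcal G$ be the analogous Banach Lie group of based maps to $G$. By Lemma 2.3, $M(\Delta)=\mathcal H/\mathcal G$.

The action is free because $\Gamma$ is finite. It is also proper: if $h_k$ and $g_kh_k$ converge, then $g_k$ converges on $\partial\Delta$, and hence on $\overline\Delta$ by the maximum principle. The derivative of the orbit map at $h$ is $h^*\alpha$, which is injective with cokernel of dimension $\kappa\cdot n$. The quotient is therefore a Hausdorff complex manifold of this dimension, over which $\mathcal H$ is a principal bundle [Bou, III, §1.5].

Restriction to a smaller disc containing the poles, or to several disjoint discs, is holomorphic. It is bijective by the description above, once paths to the discs have been chosen. It is therefore biholomorphic. This gives both the compatibility of the charts and the product structure. The last statement follows by dilating. ∎

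**Definition 2.6.** For $m\neq0$, let $P_m\subset M_m$ be the analytic subset whose only pole is $0$, and let $P=\bigsqcup_m P_m$. We write $P_j$ when $m$ is the basis vector $\mathbf e_j$. The group $\Gamma$ acts on $P$ by changing the trivialisation. The monodromy $\partial\colon P\to\Gamma$ is equivariant for this action and conjugation. Let $M^{\mathrm f}\subseteq M$ be the open subset where the covering is connected.

Using vertical paths to the poles, the locus in $M$ with exactly $N$ poles becomes the flat bundle over the unordered configuration space $\mathrm{Conf}_N(\mathbb C)$ with fibre $P^N$. The generators of the braid group $\mathrm{Br}_N$ act on adjacent factors by
$$(p,p')\longmapsto(\partial(p)\cdot p',\,p). \tag{2.2}$$
Its intersection with $M^{\mathrm f}$ consists of the tuples whose monodromies generate $\Gamma$.

**Lemma 2.7.**

1. *There is $\varepsilon\in(0,1)$ such that $\dim P_m\leq\kappa\cdot m-1-\varepsilon|m|$ whenever $|m|\geq2$.*
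2. *The space $P_j$ is a manifold of dimension $\kappa_j-1$, and $\Gamma$ acts transitively on $c_j=\pi_0(P_j)$. Requiring $h(0)$ to lie in a proper closed $G$-invariant subvariety of $D_j$ defines a nowhere dense subset of $P_j$.*

*Proof.* Taking jets at $0$ is a submersion on $\mathcal H$. So the codimension of $P_m$ in $M_m$ is at least that of the set of jets meeting $D$ to order at least $|m|$. For $|m|\geq2$ this is at least $2$, since $D$ is reduced.

Locally, $D$ is defined by a Weierstrass polynomial in a coordinate $y$, of degree at most a constant $\mu$. Once the other coordinates of $h$ are fixed, $y(z)$ must agree to order $|m|/\mu$ with one of the Puiseux roots. The codimension is thus at least $\max(2,|m|/\mu)\geq1+|m|/(2\mu)$, proving (1).

A germ of contact $\mathbf e_j$ is transverse to $D$ at a smooth point. Such germs form a path-connected space, which surjects onto $P_j/\Gamma$. The remaining statements hold because evaluation at $0$ is a submersion. ∎

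**Lemma 2.8.** *Fix a component of $P_j$ and a point $h_0$ in it. The map $h\mapsto\tilde h\tilde h_0^{-1}$ identifies this component with a quasi-projective subvariety of the affine Grassmannian $G[[z]]\backslash G(\!(z)\!)$. The subsets in Lemma 2.7(2) are Zariski closed.*

*Proof.* The monodromy is constant on the component, so $\tilde h\tilde h_0^{-1}$ is single-valued. By (2.1) it lies in a fixed quasi-projective piece of the affine Grassmannian (see [Zhu17, §1.2]). The components with this monodromy map bijectively onto the set of $g$ for which $gh_0$ has contact $\mathbf e_j$.

Let $A=\sum a_iD_i$ be very ample. If $gh_0$ has contact $m$, then $a\cdot m$ is the largest pole order of $\varphi(gh_0)$ for $\varphi\in H^0(X,\mathcal O(A))\subset\mathbb C[U]$. This is Zariski semicontinuous in $g$. Letting $A$ vary shows that our set is locally closed.

On this set, the vector $(z^{a\cdot m}\varphi(gh_0))_\varphi$ is holomorphic in $(g,z)$ and non-zero at $z=0$, where its value is algebraic in $g$. This shows that the inverse map is holomorphic, and also proves the last statement. ∎

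**The associated bundle.** If $x\in M$ has trivial monodromy around $\infty$, its bundle of factorisations has a flat trivialisation near $\infty$. It therefore extends to a $G$-bundle $E_x$ on $\mathbb P^1$. In the chart $\mathcal H$, the clutching function of $E_x$ is $\tilde h$, so these bundles form a holomorphic family.

Let $\mathrm{Pos}_\beta$ be the space of based positive maps $\mathbb P^1\to X$ of class $\beta$. Such a map is the same as a point $x$ together with a continuous trivialisation of $E_x$, normalised at $\infty$. Since $\Omega^2G$ is connected, we obtain a principal $\Omega^2G$-bundle
$$\mathrm{Pos}_\beta\longrightarrow M_\beta \tag{2.3}$$
over a union $M_\beta$ of components of $M_n$, where $n_j=\beta\cdot D_j$.

Let $R$ be the radical of $G$, let $L=G/R$, and let $\bar E_x$ be the $L$-bundle induced by $E_x$.

**Lemma 2.9.** *The map (2.3) identifies $\mathrm{Rat}_\beta(X)$ with the open subset of $M_\beta$ where $\bar E_x$ is holomorphically trivial.*

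*Proof.* Holomorphic maps correspond to normalised holomorphic trivialisations of $E_x$. These are unique. Since $H^1(\mathbb P^1,\mathcal O)=0$, they exist on an open set and vary holomorphically.

If $\bar E_x$ is trivial, then $E_x$ reduces to $R$. The degree of the reduction vanishes, because $E_x$ is topologically trivial and $\pi_1R\to\pi_1G$ is injective. So $E_x$ reduces further to a unipotent group, and is trivial. ∎

## 3. Stabilisation maps and Hurwitz spaces

Let $V$ and $V'$ be disjoint open rectangles, with $V'$ to the right of $V$. Juxtaposition is an open embedding $M(V)\times M(V')\to M$. Placing $p\in P_j$ in $V'$ defines, up to homotopy, a *stabilisation map*
$$s_p\colon M_n^{\mathrm f}\longrightarrow M^{\mathrm f}_{n+\mathbf e_j}.$$

**Proposition 3.1.** *The map $s_p$ is an isomorphism on $H_i$ if $\min(n_1,\ldots,n_r)\geq C(i+1)$. The same holds for the map that adds $p$ on the left.*

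For a finite rack with components $c_1,\ldots,c_v$, let $\mathrm{CHur}_{n_1,\ldots,n_v}$ be the homotopy quotient, by the braid group, of the set of tuples that generate the rack and have $n_j$ entries in $c_j$. We use the following result.

**Theorem 3.2** ([LL25, Theorem 1.4.1]). *There are constants $I$ and $J$, depending only on $|c_j|$ and the maximal order of an element of $c_j$, such that appending any element of $c_j$ induces an isomorphism on $H_i(\mathrm{CHur}_{n_1,\ldots,n_v};\mathbb Z)$ for $n_j>Ii+J$.*

To reduce to this, we fibre over configuration spaces and use the Künneth theorem to see that, in bounded degree, only boundedly many labels carry higher homology. This is the polynomiality argument of Palmer and Tillmann [PT21], who treat a connected space of charges.

*Proof of Proposition 3.1.* Put
$$A^m_q=H_c^{2(\kappa\cdot m-1)-q}(P_m),\qquad A=\bigoplus_{m,q}A^m_q.$$
Each $A^m_q$ is a Yetter–Drinfeld module: it has a $\Gamma$-action and a compatible $\Gamma$-grading, given by $\partial$. By Lemma 2.7, the part with $q=0$ is $\mathbb K[c]$, where $c=\bigsqcup_jc_j$. Every other non-zero summand has $q>0$ and $|m|\leq q/\varepsilon$.

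By Poincaré duality, $H_i(M_n^{\mathrm f})\cong H_c^{2\kappa\cdot n-i}(M_n^{\mathrm f})$. As in [Seg79], filter by the number $N$ of poles. The group $H_c^{2\kappa\cdot n-i}$ of the $N$-th stratum is computed by a Leray spectral sequence. After duality on $\mathrm{Conf}_N(\mathbb C)$, its terms are
$$H_{i-q}\bigl(\mathrm{Br}_N;(A^{\otimes N})^{\mathrm f}_{n,q}\bigr). \tag{3.1}$$
Here we take total contact $n$, total degree $q$, and those $\Gamma$-degrees that generate $\Gamma$.

Let $P'$ be the component of $p$. The map $s_p$ is dual to multiplication by the top class of $V'\times P'$, followed by extension by zero. It thus respects the filtration and the spectral sequences, and on (3.1) it appends the element $[P']\in c_j$. It suffices to prove that this is an isomorphism on (3.1) for $\min n\geq C(i+1)$. We use spectral sequence comparison a bounded number of times, and the resulting losses are absorbed in $C$.

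Split (3.1) according to the number $t$ of tensor factors of positive degree and their total contact $m$. We have $|m|\leq i/\varepsilon$. Shapiro's lemma and the Hochschild–Serre spectral sequence for the symmetric group $\Sigma_t$ reduce us to the groups
$$H_*\Bigl(\mathrm{Br}'_N;\bigl(A_{(1)}\otimes\cdots\otimes A_{(t)}\otimes\mathbb K[c^{N-t}]_{n-m}\bigr)^{\mathrm f}\Bigr). \tag{3.2}$$
Here $\mathrm{Br}'_N$ consists of the braids whose permutation fixes each of the first $t$ strands, and the $A_{(a)}$ are Yetter–Drinfeld modules.

For $\gamma\in\Gamma$, let $\Gamma_\gamma$ be the free $\Gamma$-set $\Gamma$ with $\partial(g)=g\gamma g^{-1}$. Every Yetter–Drinfeld module has a resolution by direct sums of the modules $\mathbb K[\Gamma_\gamma]$. The coefficients in (3.2) are exact functors of each $A_{(a)}$, so we may assume that $A_{(a)}=\mathbb K[\Gamma_{\gamma_a}]$.

Consider the rack $c\sqcup\Gamma_{\gamma_1}\sqcup\cdots\sqcup\Gamma_{\gamma_t}$ with $x\triangleright y=\partial(x)\cdot y$. Since $\partial(c)$ generates $\Gamma$, its components are its $\Gamma$-orbits. A tuple meeting every component generates the rack exactly when its monodromies generate $\Gamma$. Hence (3.2) is the homology of $\mathrm{CHur}_{n-m,1,\ldots,1}$.

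Both $|c_j|$ and the orders of its elements are at most $|\Gamma|$. Theorem 3.2 therefore applies with constants independent of $t$ and the $\gamma_a$, which proves the first statement. By (2.2), adding $p$ on the left differs from $s_p$ by the action of an element of $\Gamma$, which proves the second. ∎

## 4. Positive maps and the stable homology

In this section we prove the following, by the method of McDuff and Segal.

**Theorem 4.1.** *The inclusion $\mathrm{Pos}^{\mathrm f}_\beta\to\Omega^2_\beta X$ is an isomorphism on $H_i$ if $\min_j\beta\cdot D_j\geq C(i+1)$.*

For a bounded interval $J$, let $\Psi(J)$ be the space of positive maps $J\times[0,1]\to X$ that send the bottom edge to $x_0$. Thus the top edge, and any vertical edge belonging to the domain, map to $U$. Let $\Psi'(J)$ and $\Psi''(J)$ be the subspaces in which the left edge, respectively both vertical edges, also map to $x_0$.

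A subscript "top" denotes the space of all continuous maps with the same edge conditions. In particular, $\Psi''_{\mathrm{top}}([0,1])$ is the relative loop space $\Omega^2(X,U)$.

**Lemma 4.2.**

1. *The spaces $\Psi(\{a\})$, $\Psi([a,b))$, $\Psi'([a,b))$ and $\Psi((a,b])$ are contractible. Restriction to an unconstrained vertical edge is a fibration.*
2. *The maps $\Psi''([a,b])\to\Psi'([a,b])\to\Psi([a,b])\to M$ are weak equivalences for $a<b$.*
3. *The map $\Psi((-\eta,\eta))\to\Psi_{\mathrm{top}}((-\eta,\eta))$ becomes a weak equivalence in the colimit as $\eta\to0$.*

*Proof.* (1) The space $\Psi(\{a\})$ is the based path space of $U$. For a half-open interval, translate towards the open end and fill the vacated strip with the values on the closed end. For the last statement, lift a homotopy on the edge to $G$, extend it over the rectangle and multiply.

(2) Each of the three spaces is a principal bundle over $M((a,b)\times(0,1))$. Its group consists of the continuous maps from the rectangle to $G$ that equal $1$ on the prescribed edges, and is contractible.

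(3) Let $I=\{0\}\times[0,1]$. By restriction to $I$, the target is equivalent to the space of paths in $X$ from $x_0$ to $U$. By Lemma 2.3, the source is equivalent to the space of germs along $I$ of pairs $(g,h)$ with $g(0)=1$ and with $gh$ satisfying the edge conditions.

Given $h$, the map $g$ is determined on the bottom edge and is otherwise arbitrary. So forgetting $g$ is an equivalence, and contracting $g$ deforms $gh|_I$ to $h|_I$. A germ $h$ is the same as a real-analytic path from $x_0$ to $U$.

It remains to compare real-analytic and continuous paths. Embed $X$ real-analytically in Euclidean space, with a real-analytic tubular retraction. Approximation by Bernstein polynomials, which preserves endpoints, followed by this retraction, gives the equivalence via straight-line homotopies. ∎

**Lemma 4.3.** *Let $B$ be a simply connected polyhedron and let $Y\to Y'$ be a map over $B$. Suppose that, for $i\leq k$, the sheaves $R^ip_*\mathbb K$ of both projections are locally constant, with stalks the cohomology of the fibres. If $Y\to Y'$ is an isomorphism on $H^i$ for $i\leq k$, then so is the map of fibres for $i<k$.*

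*Proof.* Let $\mathcal C$ be the cone of the map of derived direct images. In degrees less than $k$, its cohomology sheaves are constant and its hypercohomology vanishes. Its lowest non-zero cohomology sheaf in this range would contribute to the hypercohomology, so there is none. ∎

For fibrations this is a case of Zeeman's comparison theorem, and the base may be any simply connected space.

*Proof of Theorem 4.1.* Choose $w\in\Psi''([0,1])$ with one simple pole for each element of $c$. It is full and meets every $D_j$. Taking colimits under juxtaposition with $w$ on the left, put
$$M_\infty=\operatorname*{colim}_l\Psi'([-l,0]),\qquad \mathcal E=\operatorname*{colim}_l\Psi'([-l,\eta)),\qquad \mathcal Z=\Psi((-\eta,\eta)).$$
Every component of $M$ contains a point with only simple poles. By Proposition 3.1, juxtaposition on the right with any point of $M$ is therefore a homology equivalence of $M_\infty$.

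Cover $\mathcal Z$ by the open subspaces $\mathcal Z_a$ of maps without poles on $\{a\}\times[0,1]$. For $\sigma=\{a_0<\cdots<a_p\}$, let $\mathcal Z_\sigma=\bigcap_i\mathcal Z_{a_i}$ and let $\mathcal E_\sigma$ be its preimage in $\mathcal E$. Cutting along these segments and using Lemma 4.2(1), we get
$$\mathcal Z_\sigma\simeq\prod_{i=1}^p\Psi([a_{i-1},a_i]),\qquad\mathcal E_\sigma\simeq M_\infty\times\mathcal Z_\sigma.$$
Omitting elements of $\sigma$ acts on the homotopy fibre $M_\infty$ by juxtaposition on the right.

The spaces $\mathcal E$ and $\mathcal Z$ are the homotopy colimits of these diagrams. By the gluing theorem for homology fibrations [MS76, Proposition 4], the map
$$M_\infty\simeq\mathcal E_{\{0\}}\longrightarrow\operatorname{hofib}(\mathcal E\to\mathcal Z)$$
is a homology equivalence. For continuous maps, the corresponding map is a weak equivalence by the homotopy extension property. Both $\mathcal E$ and $\mathcal E_{\mathrm{top}}$ are contractible. Letting $\eta\to0$ and using Lemma 4.2(3), we conclude that $M_\infty\to(M_\infty)_{\mathrm{top}}$ is a homology equivalence.

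Juxtaposition with $w$ is a homotopy equivalence of $\Omega^2(X,U)$. So Proposition 3.1 shows that
$$\Psi''([0,1])^{\mathrm f}_n\longrightarrow\Omega^2_n(X,U)$$
is an isomorphism on $H_i$ for $\min n\geq C(i+1)$, where $n$ records the intersection numbers with the $D_j$.

Restriction to the top edge makes both sides fibrations over $\Omega U$. The identity component of $\Omega U$ is simply connected, since $\pi_2U=\pi_2G=0$. Hence the map of fibres over the constant loop is an isomorphism in a linear range.

These fibres consist of the maps that equal $x_0$ outside the square. By (2.3) and Lemma 2.5, imposing this condition does not change the weak homotopy type of $\mathrm{Pos}^{\mathrm f}_\beta$. Restricting to the class $\beta$ finishes the proof. ∎

## 5. Hecke modifications

We now compare $\mathrm{Rat}^{\mathrm f}_\beta(X)$ with $\mathrm{Pos}^{\mathrm f}_\beta$. Throughout this section $\ell=\dim L$ is positive.

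Let $\omega\colon T_U\to\mathfrak l\otimes\mathcal O_U$ be $\alpha^{-1}$ followed by the projection $\mathfrak g\to\mathfrak l$. Its pullback to $G$ is the right-invariant Maurer–Cartan form modulo the radical. Let
$$\mathcal Q=\omega\bigl(T_X(-\log D)\bigr)\subset\mathfrak l\otimes\mathbb C(X),$$
where $T_X(-\log D)$ is the sheaf of vector fields tangent to $D$. This is a coherent $G$-equivariant sheaf containing $\mathfrak l\otimes\mathcal O_X$.

**Definition 5.1.** A pole is *ordinary* if it is simple and maps to a point where $\mathcal Q$ is locally free. Otherwise it is *special*. For $x\in M_\beta$, let $Q_x\supseteq\operatorname{ad}\bar E_x$ be the vector bundle on $\mathbb P^1$ that equals $h^*\mathcal Q$ near each ordinary pole and equals $\operatorname{ad}\bar E_x$ elsewhere.

Away from the poles, $Q_x$ is the flat bundle associated to the $\Gamma$-covering. Its flat sections are $\operatorname{Ad}(\tilde h)\xi$ for $\xi\in\mathfrak l$.

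Stratify $M^{\mathrm f}_\beta$ by the number of poles, their contacts, and which of them are ordinary. By Lemma 2.7,
$$\text{on a stratum of codimension}\leq k\text{, the special poles have }\textstyle\sum|m|\leq k/\varepsilon. \tag{5.1}$$

Each stratum $\Sigma$ is a fibre bundle $\Sigma\to S$, where $S$ remembers only the position and the component of the principal part at each ordinary pole. The fibre is
$$\Pi=\prod_{i\in I}\Pi_i,$$
where $I$ indexes the ordinary poles $z_i$. By Lemma 2.8, each $\Pi_i$ is a smooth irreducible variety. Locally, $S$ is the product of an open subset of $\mathbb C^I$ with the space of special poles.

Choose projective compactifications $\overline\Pi_i$ over which the maps to the affine Grassmannian of $L$ extend, and put $\overline\Pi=\prod\overline\Pi_i$. For fixed $s\in S$, the bundles $\bar E_x$ then extend to an algebraic family $\bar E_y$ over $\overline\Pi$.

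There are only finitely many possibilities for $\Pi_i$. So there is an integer $a$, independent of $\beta$, such that
$$Q_x(-az_i)\subseteq\operatorname{ad}\bar E_y\quad\text{near }z_i,\qquad\text{for all }x\in\Pi,\ y\in\overline\Pi. \tag{5.2}$$

**Definition 5.2.** A point $s\in S$ is *$t$-good* if $H^1(\mathbb P^1,Q_x(-t))=0$ for some $x$ above $s$. By semicontinuity, the other points form a closed analytic subset. The class $\beta$ is *$q$-positive* if, for every stratum of codimension at most $4q$, the points that are not $(4a+1)q$-good have codimension greater than $4q$ in $S$.

**Proposition 5.3.** *If $q>\ell$ and $\beta$ is $q$-positive, then $\mathrm{Rat}^{\mathrm f}_\beta(X)\to\mathrm{Pos}^{\mathrm f}_\beta$ is an isomorphism on $H^i$ for $i<q-\ell$.*

Fix such a $q$ and put $k=4q$. In the rest of this section, "good" means $(ak+q)$-good.

**The family of modifications.** Let $\mathrm{Gr}$ be the identity component of the affine Grassmannian of $L$ at $\infty$. Its $L[[z^{-1}]]$-orbits are indexed by dominant coweights $\lambda$ and have dimension $\langle2\rho,\lambda\rangle$, where $2\rho$ is the sum of the positive roots [Zhu17, §2.1].

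Let $B$ be the union of the orbits of dimension at most $q$. It is a projective variety containing all Schubert cells of dimension at most $q-\ell$. Thus $B$ is simply connected and $B\to\mathrm{Gr}$ is $(2(q-\ell)+1)$-connected.

Since $\bar E_y$ is trivialised near $\infty$, each $b\in B$ defines a modification $\bar E_{y,b}$. It satisfies
$$(\operatorname{ad}\bar E_y)(-q\infty)\subseteq\operatorname{ad}\bar E_{y,b}. \tag{5.3}$$
Consider the open subset
$$W=\{(x,b)\in M^{\mathrm f}_\beta\times B\mid\bar E_{x,b}\text{ is trivial}\}$$
and its projection $p\colon W\to B$. By Lemma 2.9, the fibre over the basepoint is $\mathrm{Rat}^{\mathrm f}_\beta(X)$.

Fix $s\in S$ and $b\in B$. We call $y\in\overline\Pi$ *regular* if the Kodaira–Spencer map
$$\bigoplus_{i\,:\,y_i\in\Pi_i}T_{y_i}\Pi_i\longrightarrow H^1(\mathbb P^1,\operatorname{ad}\bar E_{y,b}) \tag{5.4}$$
is surjective.

**Lemma 5.4.** *If $s$ is good, every irreducible closed subvariety $Z\subseteq\overline\Pi$ of codimension at most $k$ contains a regular point.*

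*Proof.* The tangent space to $\Pi_i$ at $h$ is $h^*T_X(-\log D)/(\mathfrak g\otimes\mathcal O)$. A vector $v$ in it changes the clutching function of $\bar E$ by $\omega(v)$. Let $Q'$ be obtained by enlarging $\operatorname{ad}\bar E_{y,b}$ to $h^*\mathcal Q$ at each $z_i$ with $y_i\in\Pi_i$. Then (5.4) has the same image as the connecting homomorphism of this inclusion. So $y$ is regular if and only if $H^1(Q')=0$.

Project $Z$ onto the first one, two, three, … factors of $\overline\Pi$. At all but at most $k$ steps, the dimension of the image increases by the full dimension of the new factor. If $J\subseteq I$ is the set of these steps, then $Z$ surjects onto $\prod_{i\in J}\overline\Pi_i$.

Choose $x\in\Pi$ with $H^1(Q_x(-ak-q))=0$, and then $y\in Z$ with $y_i=x_i$ for all $i\in J$. By (5.2) and (5.3),
$$Q_x\Bigl(-a\sum_{i\notin J}z_i-q\infty\Bigr)\subseteq Q',$$
with torsion quotient. Hence $H^1(Q')=0$. ∎

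The next proof bounds vanishing cycles by the dimension of their support, as is done for character sums in [Saw21].

**Lemma 5.5.** *Let $s$ be good and put $d=\dim\Pi$.*

1. *The sheaves $R^ip_!\mathbb K$ of $W\cap(\Pi\times B)\to B$ are locally constant for $i>2d-k$.*
2. *The points $x\in\Pi$ for which $\bar E_x$ has splitting type $\lambda$ with $\langle2\rho,\lambda\rangle>q$ have codimension greater than $q-\ell$.*

*Proof.* Suppose that $y$ is regular for $b$. Near $y$, write $\overline\Pi=V\times Y$, where $V$ is the smooth product of those $\Pi_i$ that contain $y_i$. Let $T$ be the base of a miniversal deformation of $\bar E_{y,b}$. It is smooth, and the classifying map $V\times Y\times B\to T$ is a submersion along $V$.

By the implicit function theorem, a change of coordinates on $V$, depending on $Y\times B$, makes this map a linear projection of $V$. In these coordinates the subset $W\cap(\Pi\times B)$ is independent of the point of $B$.

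(1) Let $\mathcal K$ be the constant sheaf on this subset, extended by zero to $\overline\Pi\times B$. The sheaves in question are constructible, so it suffices to check that specialisation along each holomorphic disc in $B$ is an isomorphism. By properness, the cone of specialisation at $b$ is $R\Gamma(\overline\Pi,\phi)$. Here $\phi$ is the cone of the map from $\mathcal K_b$ to the nearby cycles.

Nearby cycles are exact for the perverse t-structure [KS90, §10.3], so $\dim\operatorname{supp}\mathcal H^u(\phi)\leq d-u$. Also, $\phi$ vanishes near every regular point, so Lemma 5.4 gives $\dim\operatorname{supp}\phi\leq d-k-1$. Thus $H^v(\overline\Pi,\mathcal H^u(\phi))$ vanishes unless
$$v\leq(d-u)+(d-k-1).$$
The cone therefore vanishes in degrees at least $2d-k$, as required.

(2) In $T$, the locus of type $\lambda$ has codimension
$$\sum_{\text{positive roots }\chi}\max(\langle\chi,\lambda\rangle-1,0)\geq\langle2\rho,\lambda\rangle-\ell.$$
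Take $b$ to be the basepoint. The closed subset of $\overline\Pi$ defined by $\langle2\rho,\lambda\rangle>q$ then has codimension greater than $q-\ell$ at each regular point. A component of smaller codimension would contradict Lemma 5.4. ∎

*Proof of Proposition 5.3.* Write $N=\dim M_\beta$.

*Step 1: the projection to $B$.* Let $K\subseteq B$ be a compact contractible subpolyhedron and let $b\in K$. We claim that
$$H^i_c\bigl(p^{-1}(K\smallsetminus b)\bigr)=0\qquad\text{for }i>2N-k+2q. \tag{5.5}$$
It suffices to check this over each stratum $\Sigma$. If $\Sigma$ has codimension greater than $k$, it holds for dimension reasons.

Otherwise, use the Leray spectral sequence with compact supports over $S$. A locally constant sheaf on $K$ has no compactly supported cohomology on $K\smallsetminus b$. By Lemma 5.5(1), the fibre over a good point thus has no $H^i_c$ above degree $2d-k+2q$. Every fibre has none above degree $2d+2q$, and the points that are not good have real codimension greater than $2k$. This proves (5.5).

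It follows that $H^i(K,Rp_!\mathbb K)$ maps isomorphically to every stalk over $K$ when $i>2N-2q$. So $R^ip_!\mathbb K$ is locally constant in these degrees. Since $W$ is open in the product of $B$ with an oriented manifold, Verdier duality gives
$$Rp_*\mathbb K\cong R\mathcal Hom(Rp_!\mathbb K[2N],\mathbb K).$$
Hence, for $i<2q$, the sheaf $R^ip_*\mathbb K$ is locally constant with stalks the cohomology of the fibres.

*Step 2: the projection to $M^{\mathrm f}_\beta$.* Let $\bar E_x$ have type $\lambda$. Since $B$ is invariant under $L[[z^{-1}]]$, we may identify $\bar E_x$ with the standard bundle of type $\lambda$, with its standard trivialisation at $\infty$.

The modifications that make this bundle trivial form a translate of the big cell of $\mathrm{Gr}$. Its centre is a torus-fixed point in an orbit of dimension $\langle2\rho,\lambda\rangle$. A one-parameter subgroup of the product of the maximal torus and loop rotation contracts the cell onto its centre, and preserves the closed set $B$. The fibre of $W$ over $x$ is therefore contractible if $\langle2\rho,\lambda\rangle\leq q$, and empty otherwise.

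An open subset of a product projects by a microfibration, and a microfibration with contractible fibres is a weak equivalence [Wei05, Lemma 2.2]. So $W$ is equivalent to its image in $M_\beta^{\mathrm f}$. By Lemma 5.5(2) and $q$-positivity, the complement of this image has codimension greater than $q-\ell$. Thus $W\to M^{\mathrm f}_\beta$ is an isomorphism on $H^i$ for $i\leq q-\ell$.

*Step 3: comparison.* Let $W_{\mathrm{top}}\to M^{\mathrm f}_\beta\times B$ be the bundle of continuous trivialisations of $\bar E_{x,b}$, modulo constants. Holomorphic trivialisations define a map $W\to W_{\mathrm{top}}$.

The fibre of $W_{\mathrm{top}}\to M^{\mathrm f}_\beta$ is the homotopy fibre of the classifying map $B\to\mathrm{Gr}\to\Omega^2_0BL$. The second of these maps is a weak equivalence [PS86, §8.6], so this fibre is $2(q-\ell)$-connected. By Step 2, $W\to W_{\mathrm{top}}$ is an isomorphism on $H^i$ for $i\leq q-\ell$.

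By Step 1, we may now apply Lemma 4.3 over $B$. Over the basepoint, the fibre of $W$ is $\mathrm{Rat}^{\mathrm f}_\beta(X)$. The fibre of $W_{\mathrm{top}}$ is equivalent to $\mathrm{Pos}^{\mathrm f}_\beta$, by (2.3) and the equivalence $\Omega^2G\simeq\Omega^2L$. ∎

## 6. Positivity and stability

We can now state and prove Theorem A.

**Theorem 6.1.** *Suppose that $G$ is solvable or that $D$ has normal crossings. Then $\mathrm{Rat}^{\mathrm f}_\beta(X)\to\Omega^2_\beta X$ is an isomorphism on $H_i(-;\mathbb Z)$ for $\delta(\beta)\geq C(i+1)$. If $\Gamma$ is nilpotent, the same holds for $\mathrm{Rat}_\beta(X)$. If $G$ is solvable, $\delta(\beta)$ may be replaced by $\min_j\beta\cdot D_j$.*

The remaining ingredient is an estimate, which we prove after deducing the theorem.

**Proposition 6.2.** *Suppose that $\ell>0$ and that $D$ has normal crossings. Let $k,t\geq0$ and let $\Sigma\to S$ be a stratum of $M^{\mathrm f}_\beta$ of codimension at most $k$. If $\delta(\beta)\geq C(k+t+1)$, then the points of $S$ that are not $t$-good have codimension greater than $k$.*

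*Proof of Theorem 6.1.* If $G$ is solvable, then $L$ is trivial and $\Omega^2G$ is contractible. So $\mathrm{Rat}^{\mathrm f}_\beta(X)\simeq\mathrm{Pos}^{\mathrm f}_\beta$ by Lemma 2.9. Otherwise, Proposition 6.2 shows that $\beta$ is $q$-positive for $\delta(\beta)\geq Cq$, and Proposition 5.3 applies.

In both cases, Theorem 4.1 gives the result over every field, with constants independent of the field. The integral statement follows by applying the universal coefficient theorem to the mapping cone.

If $\Gamma$ is nilpotent, each proper subgroup lies in a proper normal subgroup. A curve with a simple pole on every $D_j$ is then full. By Lemma 2.7, the remaining curves have codimension at least $\varepsilon\min_j\beta\cdot D_j$ in the manifold $\mathrm{Rat}_\beta(X)$. Removing them does not change the homology in a linear range. Finally, a finite subgroup of a connected solvable group is abelian. ∎

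*Proof of Corollary B.* By the local structure theorem [BLV86], the open Borel orbit has the form $N\times(Z/Z_0)$. Here $N$ is the unipotent radical of a parabolic subgroup, $Z$ is the connected centre of a Levi factor, and $Z_0$ is the stabiliser in $Z$ of a suitable point.

Choose a subtorus $A\subseteq Z$ that maps isogenously onto $Z/Z_0$. The solvable group $N\rtimes A$ acts transitively on the orbit, with finite stabiliser $A\cap Z_0$. Now apply Theorem 6.1. ∎

The first step of the next proof adapts the argument of Landesman and Litt [LLi24] for bounding the instability of isomonodromic deformations.

*Proof of Proposition 6.2.* Fix the special poles. Suppose, for a contradiction, that some locally closed submanifold $Y\subset\mathbb C^I$ of codimension at most $k$ consists of points that are not $t$-good.

Choose a small product open set $O\subset Y\times\prod_i\Pi_i$ on which the splitting type $d_1\leq\cdots\leq d_\ell$ of $Q_x$ is constant. Then $d_1<t$. Let $\sigma=C_1(k+1)$, where $C_1\geq a$ is an integer to be chosen in Step 1. Let $u$ be the first index with $d_{u+1}-d_u>\sigma$, or $u=\ell$ if there is none.

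The summands of index greater than $u$ form subbundles $F_x\subset Q_x$ that vary holomorphically over $O$. They satisfy
$$\deg(Q_x/F_x)\leq\ell(t+\ell\sigma). \tag{6.1}$$

*Step 1: $F_x$ is flat.* Write $F\subset Q$ for $F_x\subset Q_x$. Let $\theta$ be the second fundamental form, a meromorphic section of $\mathcal Hom(F,Q/F)\otimes\Omega^1$. It is holomorphic away from the poles of $x$. By (2.1) and (5.1), its pole orders at the special poles add up to at most $Ck$.

Take holomorphic vector fields $v_i$ near the ordinary poles $z_i$, and precompose the principal parts with their flows. This deforms $x$ within $\Sigma$, moving $z_i$ with velocity $-v_i(z_i)$.

Near $z_i$, the bundle $Q$ is glued to the flat bundle by the matrix $\Phi_i$ of a flat frame. The Kodaira–Spencer class of $Q$ is therefore represented by $(v_i\Phi_i'\Phi_i^{-1})_i$. Its image in $H^1(\mathcal Hom(F,Q/F))$ is represented, up to sign, by $(\theta(v_i))_i$.

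If $(v_i(z_i))_i$ is tangent to $Y$, then $F$ deforms with $Q$, so this image vanishes. By Serre duality,
$$\sum_{i\in I}\operatorname{Res}_{z_i}\bigl(v_i\cdot\operatorname{tr}(\zeta\theta)\bigr)=0\qquad\text{for all }\zeta\in H^0\bigl(\mathcal Hom(Q/F,F)\otimes\Omega^1\bigr).$$
Taking fields that vanish at the $z_i$ shows that the quadratic differential $\operatorname{tr}(\zeta\theta)$ has at most simple poles there. Its vector of residues then annihilates the tangent space of $Y$. There are no non-zero holomorphic quadratic differentials on $\mathbb P^1$, so these differentials span a space of dimension at most $k+Ck$.

On the other hand, $\mathcal Hom(Q/F,F)\otimes\Omega^1$ is a sum of line bundles of degree at least $\sigma-1$. If $\theta\neq0$, then $\zeta\mapsto\operatorname{tr}(\zeta\theta)$ is injective on the sections of one summand. The span then has dimension at least $\sigma$. Choosing $C_1$ large forces $\theta=0$.

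*Step 2: $F_x$ comes from $X$.* Since $x$ is full, the flat subbundle $F_x$ corresponds to a $\Gamma$-invariant proper subspace $\mathfrak f\subset\mathfrak l$.

Fix the positions of the poles. If $x,x'\in O$ differ only in the factor $\Pi_i$, then $Q_x\subseteq Q_{x'}(az_i)$ by (5.2). The induced map $F_x\to(Q_{x'}/F_{x'})(az_i)$ vanishes for degree reasons, since $\sigma\geq a$. Thus $\mathfrak f$ is constant on $O\cap\Pi$.

Let $\mathcal F\subset\mathcal Q$ be the saturated subsheaf with fibre $\operatorname{Ad}(g)\mathfrak f$ at $gx_0$, and put $\mathcal L=\det(\mathcal Q/\mathcal F)$. The sheaf $\mathcal Q/\mathcal F$ is locally free outside a $G$-invariant subset of codimension at least two. By Lemma 2.7(2), we may choose $x\in O\cap\Pi$ so that its ordinary poles avoid this subset.

*Step 3: comparing degrees.* The group $\Gamma$ acts on $\det(\mathfrak l/\mathfrak f)$ by a character. So $\mathcal L^{\otimes|\Gamma|}$ has a $G$-invariant rational section, with divisor $\sum\nu_jD_j$ say. This induces a flat meromorphic section of $\det(Q_x/F_x)^{\otimes|\Gamma|}$, whose order at an ordinary pole on $D_j$ is $\nu_j$.

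At a pole of contact $m$, (2.1) shows that the lattice $Q_x$ lies between $z^{C|m|}$ and $z^{-C|m|}$ times the lattice spanned by the flat sections, after adjoining $z^{1/|\Gamma|}$. The same bounds hold for the images of these lattices in the quotient by $\mathfrak f$. Hence $|\nu_j|\leq C$, and the order of our section at a special pole is at most $C|m|$ in absolute value. These constants do not depend on $\mathfrak f$. By (5.1) and (6.1),
$$\beta\cdot\mathcal L\leq\deg(Q_x/F_x)+Ck\leq C(k+t+1). \tag{6.2}$$

*Step 4: $\mathcal L$ is effective and non-trivial.* The inclusion $\mathfrak l\otimes\mathcal O_X\subseteq\mathcal Q$ gives a map $\Lambda^u\mathfrak l\to H^0(X,\mathcal L)$. These sections generate $\mathcal L$ on $U$, where they are the Plücker coordinates of $gx_0\mapsto\operatorname{Ad}(g)\mathfrak f$. In particular, $\mathcal L$ is effective.

Suppose that $\mathcal L$ is trivial. Then these sections are constant, so $\mathfrak f$ is an ideal. Moreover, $(\mathfrak l/\mathfrak f)\otimes\mathcal O_X\to\mathcal Q/\mathcal F$ is an isomorphism outside codimension two. By the definition of $\mathcal Q$, the form $\omega$ modulo $\mathfrak f$ is then a global logarithmic $1$-form on $(X,D)$.

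Since $D$ has normal crossings, this form is closed [Del71, 3.2.14]. The Maurer–Cartan equation now says that $\mathfrak l/\mathfrak f$ is abelian. This is impossible for a non-zero quotient of a semisimple Lie algebra.

So $\mathcal L$ is the class of a non-zero effective divisor, and $\beta\cdot\mathcal L\geq\delta(\beta)$. This contradicts (6.2) when the constant in the statement is large enough. ∎

**Remark 6.3** (*The hypothesis on the boundary*). Normal crossings are used only in Step 4. The theorem therefore holds whenever no simple quotient of $\mathfrak g$ has a Maurer–Cartan form that is logarithmic at the generic points of $D$.

This condition fails for the quintic del Pezzo threefold and the Mukai–Umemura threefold with their $\mathrm{SL}_2$-actions. There $D$ is anticanonical, so the varieties $\Pi_i$ are points. Theorem A applies to their equivariant log resolutions, but we make no claim about rational curves on these two threefolds themselves.
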